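\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathcal F}
\newcommand{\fl}{\mathrm f}
\newcommand{\di}{\mathrm d}

\title{On the Welfare Cost of Dominant Strategies\\ in Auctions with Gross Substitutes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent With gross substitutes bidders, welfare can be maximized in ex-post equilibrium using polynomial communication. We determine how much welfare is lost when truth-telling must be a dominant strategy. On $m$ items, every deterministic, individually rational dominant-strategy mechanism with public messages, non-negative payments and $2^\gamma$ bits of communication has approximation ratio $\Omega\big(\sqrt{m/(\gamma\log(2m/\gamma))}\big)$. This matches the known upper bound $O(\sqrt{m/\gamma})$ up to the square root of a logarithm and improves the previous lower bound $\Omega((m/\gamma)^{1/7})$. It settles the optimal exponent, which is $1/2$, in a question of Dobzinski, Ron and Vondr\'ak.

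\vspace{0.15in}
\noindent\textbf{Keywords:} dominant strategies, combinatorial auctions, gross substitutes, communication complexity, matroids
\end{abstract}

\section{Introduction}

A bidder's valuation for bundles of $m$ items is usually too long to report, so a combinatorial auction has to ask questions adaptively. When valuations satisfy the gross substitutes condition of \citet{KC82}, polynomially many bits suffice to find an efficient allocation \citep{NS06}. Vickrey--Clarke--Groves (VCG) payments then make truthful answers an ex-post equilibrium.

They do not make truthful answers dominant. Suppose that Ann and Bob compete for a painting, and that Ann's willingness to pay depends on which other items she will receive. The auctioneer would like to hear everyone's reports, offer Ann the painting, and pass it to Bob if she declines. But Ann then decides after seeing Bob's report, and she could reward a false one. To keep truth-telling dominant, the auctioneer may have to fix Bob's outcome before learning Ann's decision. The painting will then sometimes go unsold.

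\citet{DRV22} showed that exact efficiency in dominant strategies requires exponential communication, and asked which approximation ratio is achievable. With $2^\gamma$ bits, the best known ratio is $O(\sqrt{m/\gamma})$ \citep{QW24}, and the best known lower bound is $\Omega((m/\gamma)^{1/7})$ \citep{Qiu26}. We prove the lower bound
\[
\Omega\left(\sqrt{\frac{m}{\gamma\log(2m/\gamma)}}\right).
\]
With polynomial communication, the optimal ratio is thus between $\Omega(\sqrt m/\log m)$ and $O(\sqrt{m/\log m})$, on a domain where ex-post implementation attains ratio $1$.

Section~\ref{sec:frame} sets up the model, Section~\ref{sec:lower} develops the lower bound, Section~\ref{sec:app} draws its consequences, and Section~\ref{sec:con} concludes. The appendix contains the proofs. We first outline the argument and relate it to earlier work.

\vspace{5mm}
\noindent\textit{Outline of the proof.}
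Each bidder likes a set of items, half of which are her own and half of which form a set $B$ that everyone likes. There is also a special item $e^*$, the painting. A good approximation must either give $e^*$ to a high bidder or give someone a large bundle with few items of $B$. We call such a bundle \textit{lean}.

We construct gross substitutes valuations whose marginal value for $e^*$, given a lean bundle, cannot be conveyed in a short message. We then find a round in which the mechanism must commit to the bidders' outcomes. A bidder who receives a lean bundle can raise her value for $e^*$ until her message in that round no longer reveals whether she will buy it. The mechanism must reserve $e^*$ for her, and at some profile she declines it. At that profile, the approximation guarantee forces another bidder to receive a lean bundle, and she raises her own value in turn. The values for $e^*$ therefore rise without end. This is impossible, since wasting a sufficiently valuable item violates the guarantee.

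\vspace{5mm}
\noindent\textit{Comparison with \citet{Qiu26}.}
Following \citet{DRV22}, Qiu turns a dominant-strategy mechanism into a one-round algorithm and applies a lower bound for such algorithms. He also uses a special item, and counterfactual valuations that are consistent with a bidder's message. Hardness of one-round approximation cannot by itself give an exponent above $1/3$, because one-round algorithms attain $\tilde O(m^{1/3})$ even for XOS valuations \citep{DNO14}. We make no such reduction. We use the bidders' exact purchase thresholds along a sequence of adaptively chosen profiles. Qiu's bound holds for the subclass of Rado valuations, with values in an $O(m)$-bit floating-point range. Our construction uses other gross substitutes valuations, with $m$-bit integer values.

\vspace{5mm}
\noindent\textit{Sketch of applications.}
Together with the mechanism of \citet{QW24}, our bound identifies the optimal exponent for gross substitutes. The same conclusion follows for every class between gross substitutes and subadditive valuations.

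\vspace{5mm}
\noindent\textit{Other related literature.}
\citet{FS09} initiated the study of the communication cost of incentives, and \citet{RSTWZ21} first separated ex-post from dominant-strategy implementation exponentially. For general monotone valuations, \citet{DRV22} show that a bidder's outcome is essentially fixed after her first informative message. Section~\ref{sec:commit} proves a statement in this spirit using only gross substitutes valuations. Instances with common and private items, and the hiding of a relevant set among random decoys, come from \citet{DNO14}. Our matroids adapt the truncation and uncrossing method of \citet{BH18}, and we add their rank functions using a criterion of \citet{Sh12}.

\section{Framework}\label{sec:frame}

\subsection{Environments}

There is a set $M$ of $m$ items and a set $N$ of $n$ bidders. A valuation is a monotone function $v:2^M\to\mathbb R_+$ with $v(\varnothing)=0$, and utility is value minus payment. We write $S+e$ for $S\cup\{e\}$, and $\chi_e$ for the valuation that equals $1$ on bundles containing $e$ and $0$ otherwise. Logarithms are in base $2$.

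For distinct $a,b\notin S$, put
\[
\Delta_{ab}v(S)=v(S+a)+v(S+b)-v(S+a+b)-v(S).
\]
We use the following characterization \citep{RGP02}. A valuation is \textit{gross substitutes} if and only if every $\Delta_{ab}v(S)$ is non-negative and, for all $S$ and distinct $a,b,c\notin S$, the minimum of $\Delta_{ab}v(S)$, $\Delta_{ac}v(S)$, $\Delta_{bc}v(S)$ is attained at least twice. Adding an additive valuation preserves this property.

The domain $V$ consists of the gross substitutes valuations with integer values at most $2^m$. We change the unit of money so that values are the multiples of $\delta=2^{-\lfloor m/2\rfloor}$ up to $2^{\lceil m/2\rceil}$.

\subsection{Dominant-Strategy Mechanisms}

We use the blackboard model of \citet{DRV22} and \citet{Qiu26}. A mechanism is a finite rooted tree. At each internal node the bidders simultaneously send public messages, possibly empty, and each combination of messages leads to its own child. Each leaf specifies disjoint bundles and payments. A strategy chooses a message at every node, and the mechanism prescribes a strategy $s_i(v_i)$ for each $v_i\in V$. Prescribed play at a profile $v$ gives bidder $i$ a bundle $X_i(v)$ and a payment $p_i(v)$.

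\begin{definition}
A mechanism is a \textit{dominant-strategy mechanism} if $s_i(v_i)$ is a best response for $v_i$ to every strategy profile of the other bidders, and $0\le p_i(v)\le v_i(X_i(v))$ for all $i$ and $v$. It is an \textit{$\alpha$-approximation} if, at every profile $v$, the welfare $\sum_i v_i(X_i(v))$ is at least $1/\alpha$ times the optimal welfare.
\end{definition}

The mechanism \textit{uses $L$ bits} if every transcript has at most $L$ bits. We need only two consequences: the tree has depth at most $L$, and every message is a string of at most $L$ bits.

The \textit{menu} of bidder $i$ at $v_{-i}$ is the set of \textit{options} $(X_i(w,v_{-i}),p_i(w,v_{-i}))$ for $w\in V$. A bidder with valuation $w$ receives a best option in her menu. Denote her utility by $U_i(w\mid v_{-i})$.

For a node $h$, let $V_i(h)$ be the set of valuations whose prescribed strategy sends bidder $i$'s messages on the path from the root to $h$. We call $V(h)=\prod_iV_i(h)$ a \textit{box}. At an internal node $h$, the messages partition $V_i(h)$ into non-empty \textit{cells}. Choosing one cell for each bidder gives the box of a child of $h$.

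\subsection{Preliminary Results}

Fix a dominant-strategy $\alpha$-approximation with $\alpha n<m$, where $m$ is large. The first proposition is the only place where we use dominance beyond ex-post incentive compatibility.

\begin{proposition}\label{prop:splice}
Let $Z$ be a box, $v\in Z$, $v'_{-i}\in Z_{-i}$, and $w\in V\setminus Z_i$. Then
\[
U_i(w\mid v'_{-i})\ge w(X_i(v))-p_i(v).
\]
\end{proposition}

The reason is that the other bidders can behave as $v_{-i}$ if $i$ stays in the box and as $v'_{-i}$ if she leaves it. This argument is standard \citep{RSTWZ21,DRV22}. \citet[Proposition 2]{WZ25} give the corresponding necessary and sufficient condition for general information structures.

Let $\Lambda_a=m^{5+a}$ for $a=0,\dots,6$. A profile $v_{-i}$ \textit{blocks} an item $f$ if some $j\ne i$ has $v_j(\{f\})\ge\Lambda_6$ and $v_j(M\setminus\{f\})\le\Lambda_5$, while $v_k(M)\le\Lambda_5$ for all $k\neq i,j$.

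\begin{proposition}\label{prop:prices}
Let $f$ be an item.
\begin{enumerate}
\item[(i)] If $v_k(M)\le y$ for all $k\ne i$, where $y\le\Lambda_5$ is a positive integer, then some option containing $f$ in the menu at $v_{-i}$ costs at most $my$.
\item[(ii)] If $v_{-i}$ blocks $f$, then every option containing $f$ in the menu at $v_{-i}$ costs at least $\Lambda_5$.
\end{enumerate}
\end{proposition}

\section{The Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ with the following property. Let $\alpha\ge2$ and $L\ge m$ be integers, and suppose that
\[
n\ge c_0\,\alpha\log\alpha\qquad\text{and}\qquad m\ge c_0\,\alpha^2\log\alpha\,\log L .
\]
Then no dominant-strategy mechanism for gross substitutes bidders that uses $L$ bits is an $\alpha$-approximation.
\end{theorem}

Throughout this section, suppose that such a mechanism exists. Let
\[
q=2\lceil\log\alpha\rceil+16,\qquad D=8q,\qquad R=D\lceil 800\log L/D\rceil,\qquad K=8\alpha R .
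\]
By fixing the valuations of surplus bidders at zero, we may assume that $n=32\alpha D$. Since $D=O(\log\alpha)$ and $R=O(\log L)$, a large enough $c_0$ ensures that $m$ is large and that $m\ge(n+1)K+1$. In particular, $8\alpha n<m$ and $n\le2\sqrt m$. Fix an item $e^*$.

\subsection{Valuations with Hidden Clauses}

Let $Y\subseteq M\setminus\{e^*\}$ have size $2K$, and put $E=Y+e^*$. A \textit{clause} is a pair consisting of a subset of $E$ and a discount in $\{0,1\}$. Each $K$-subset $C$ of $Y$ gives three clauses:
\[
\text{\textit{flexible}: } C^{\fl}=(C+e^*,0),\qquad
\text{\textit{discounted}: } C^{\di}=(C,1),\qquad
\text{\textit{rigid}: } (C,0).
\]
A \textit{family} $\F=((C_\ell,\sigma_\ell))_\ell$ is a finite list of such clauses, and $+$ denotes concatenation. It is \textit{spread} if any $q$ of its clauses leave fewer than $R/4$ items of $Y$ uncovered.

The \textit{scales} are the numbers $s=R,2R,4R,\dots$ that do not exceed $2K$. At scale $s$, clause $\ell$ asks for a quota of $s/D-\sigma_\ell$ items from $C_\ell$. For a set $J$ of indices, let $C_J=\bigcup_{\ell\in J}C_\ell$.

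\begin{definition}
For a family $\F$ and a bundle $T$, let
\begin{align*}
\phi_s(T,J)&=s-\sum_{\ell\in J}(s/D-\sigma_\ell)+|T\cap C_J|,\\
r_s(T)&=\min\Big\{|T\cap E|,\ \min_{|J|\le q}\phi_s(T,J)\Big\},\\
u_{\F}(T)&=m\,|T\cap Y|+\sum_s r_s(T).
\end{align*}
\end{definition}

Thus $u_\F$ is nearly additive on $Y$, with a small loss when a large bundle misses some quota. There are fewer than $m$ scales, so
\begin{equation}\label{eq:bounds}
m\,|T\cap Y|\le u_\F(T)\le 2m\,|T\cap Y|+m\,\chi_{e^*}(T).
\end{equation}

\begin{proposition}\label{prop:gs}
If $\F$ is spread, then $u_\F$ is a gross substitutes valuation.
\end{proposition}

For a $K$-subset $B$ of $Y$, call a bundle $T$ \textit{lean} if $|T\cap Y|\ge R$ and $|T\cap B|<|T\cap Y|/(2D)$. Using all scales lets one clause detect lean bundles of every size.

\begin{proposition}\label{prop:compare}
Let $\F$ be spread.
\begin{enumerate}
\item[(i)] Adding clauses weakly lowers $u_\F$. For every bundle $T$, all but a fraction $2e^{-R/32}$ of the $K$-subsets of $Y$ \emph{spare $T$ under $\F$}, in the following sense: adding any number of clauses built on these subsets leaves the value of $T$ unchanged.
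\item[(ii)] Making the flexible clauses of $\F$ rigid weakly lowers $u_\F$, and does not change it on bundles without $e^*$.
\item[(iii)] Suppose that $\F$ has no flexible clause and that $\F+B^{\fl}$ is spread. Then $u_{\F+B^{\di}}(T)=u_{\F+B^{\fl}}(T)$ if $e^*\in T$, and $u_{\F+B^{\di}}(T)\ge u_{\F+B^{\fl}}(T)+1$ if $e^*\notin T$ and $T$ is lean.
\end{enumerate}
\end{proposition}

By (iii), switching from $B^{\fl}$ to $B^{\di}$ makes a bidder who holds a lean bundle less willing to buy $e^*$. By (i), we can hide the switch among random decoys without disturbing her choice. Part (ii) lets us neutralize old decoys.

\subsection{Commitment}\label{sec:commit}

The mechanism need not commit in its first round. For example, it may first raise a price clock and dismiss some bidders. To locate a round in which it does commit, we classify cells by whether they contain very high valuations.

\begin{definition}
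A valuation $w\in V$ is \textit{small} if $w(M)\le\Lambda_0$. A \textit{top valuation} has the form $w+\Lambda_6\chi_e$ with $w$ small and $e\in M$. A cell is \textit{narrow} if it contains no top valuation. It is \textit{wide} if it contains both a small valuation and a top valuation.
\end{definition}

A bidder in a narrow cell is guaranteed the utility of every option that she can still receive.

\begin{proposition}\label{prop:narrow}
Let $Z$ be a product of cells in which $Z_i$ is narrow. For all $v\in Z$, $v'_{-i}\in Z_{-i}$ and small $w$,
\[
U_i(w\mid v'_{-i})\ge w(X_i(v))-p_i(v).
\]
In particular, a small valuation has the same utility against all profiles in $Z_{-i}$ if it belongs to $Z_i$.
\end{proposition}

Let $\mu$ be the distribution of $u_{B^{\fl}}+\xi\chi_{e^*}$, where $Y$ is a uniform $2K$-subset of $M\setminus\{e^*\}$, $B$ is a uniform $K$-subset of $Y$, and $\xi$ is an independent uniform multiple of $\delta$ in $[0,1/2)$. Put $\eta=2e^{-K/4}$.

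\begin{proposition}\label{prop:node}
There are an internal node $h$, a set $I$ of at least $n/2$ \emph{active} bidders, and valuations $\bar v_i\in V_i(h)$ in the support of $\mu$ for $i\notin I$, with the following properties.
\begin{enumerate}
\item[(i)] For $i\in I$, a valuation drawn from $\mu$ lies in a narrow cell at $h$ with probability at least $1-L\eta$.
\item[(ii)] Against every profile in $V_{-i}(h)$, bidder $i$ receives no item if $i\notin I$ and her valuation is $\bar v_i$, or if $i\in I$ and her valuation is small and outside $V_i(h)$.
\item[(iii)] Consider a product of cells at $h$, each containing a small valuation, in which some active bidder's cell is wide. At every profile in this box, a bidder with a small valuation in a narrow cell receives no item.
\end{enumerate}
\end{proposition}

From now on, all cells are cells at this node $h$, and each bidder $i\notin I$ has valuation $\bar v_i$.

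\subsection{Escalation}

We draw the following objects after $h$ and $I$ have been fixed. Choose uniformly at random disjoint $K$-subsets $B$ and $A_i$ $(i\in I)$ of $M\setminus\{e^*\}$, and let $Y_i=A_i\cup B$. Let $G=4m^4+1$ and $\kappa=L^{17}$. Independently for each $i\in I$, draw:
\begin{itemize}
\item a uniform multiple $\xi_i$ of $\delta$ in $[0,1/2)$, which defines the grid $\Gamma_i=\{\xi_i+j/2: j=0,\dots,G-1\}$;
\item \textit{pools} $\Pi_{i,1},\dots,\Pi_{i,G}$, each consisting of $\kappa-1$ independent clauses that are uniform among the flexible and discounted clauses on $Y_i$.
\end{itemize}
Let $\F_{i,g}$ be $\Pi_{i,1}+\dots+\Pi_{i,g}$ with all flexible clauses made rigid, so that $\F_{i,0}$ is empty. For $x\in\Gamma_i$ and $g\ge1$, define
\[
v_i^{0,x}=u_{B^{\fl}}+x\chi_{e^*},\qquad
v_i^{g,x}=u_{\F_{i,g-1}+\Pi_{i,g}+B^{\fl}}+x\chi_{e^*}.
\]
These valuations are small whenever their families are spread. Each $v_i^{0,\xi_i}$ has distribution $\mu$.

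\begin{definition}\label{def:state}
A \textit{state} consists of a profile $v$, a \textit{witness} profile $v^\circ$, and an active bidder $i_0$, such that:
\begin{enumerate}
\item for each $i\in I$, $v_i=v_i^{g_i,x_i}$ for some $g_i$ and some $x_i\in\Gamma_i$; its family is spread, and it lies in a narrow cell;
\item $v^\circ_{-i_0}=v_{-i_0}$, and $v^\circ_{i_0}$ lies in the same cell as $v_{i_0}$ and equals $u_\F+x_{i_0}\chi_{e^*}$ for a spread family $\F$ on $Y_{i_0}$;
\item no bidder other than $i_0$ receives $e^*$ at $v$ or at $v^\circ$, and $i_0$ receives it at $v^\circ$ only if $x_{i_0}<1$.
\end{enumerate}
\end{definition}

At the witness, $e^*$ contributes almost nothing to welfare. Since $B$ has only $K$ items, some bidder must receive a lean bundle. She moves to her next pool and raises $x_i$ to a point where she buys $e^*$ under $B^{\fl}$ and declines it under $B^{\di}$. The fresh pool hides this difference from her message at $h$. The random shifts $\xi_j$ exclude exact ties, so no other bidder can pick up the declined item.

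\begin{proposition}\label{prop:escalate}
With positive probability there is an infinite sequence of states, in which each step strictly increases one $x_i$ and leaves the other $x_j$ unchanged.
\end{proposition}

The grids are finite, so no such sequence exists. This contradiction proves Theorem~\ref{thm:main}.

\section{Applications}\label{sec:app}

\subsection{The Optimal Ratio for Gross Substitutes}

\citet{QW24} prove that, for every $k=\Omega(\log m)$, a maximal-in-range mechanism using $2^{O(k)}$ simultaneous value queries is an $O(\sqrt{m/k})$-approximation for subadditive valuations. It has one round and uses VCG payments, so it is a dominant-strategy mechanism. Theorem~\ref{thm:main} shows that it is nearly optimal already for gross substitutes.

\begin{theorem}\label{thm:ratio}
There is an absolute constant $c_1$ such that, for $\sqrt m\le n\le m$ and $c_1\log m\le\gamma\le m$, the best approximation ratio of a dominant-strategy mechanism for gross substitutes bidders using $2^\gamma$ bits is
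\[
\Omega\left(\sqrt{\frac{m}{\gamma\log(2m/\gamma)}}\right)\qquad\text{and}\qquad O\left(\sqrt{\frac m\gamma}\right).
\]
\end{theorem}

In particular, for fixed $\varepsilon\in(0,1/2)$, an $m^{1/2-\varepsilon}$-approximation requires $2^{\Omega(m^{2\varepsilon}/\log m)}$ bits.

\subsection{Larger Classes of Valuations}

A mechanism for a larger domain restricts to one for $V$, and the upper bound holds for all subadditive valuations. Theorem~\ref{thm:ratio} therefore also holds for submodular, XOS and subadditive bidders. For these classes it improves the exponents $1/7$, $1/5$ and $1/5$ that follow from \citet{Qiu26}. For submodular bidders, \citet{QW24} prove a lower bound of the same order for maximal-in-range mechanisms. Our theorem makes no assumption on the form of the allocation rule.

\section{Conclusion}\label{sec:con}

Gross substitutes makes exact efficiency cheap in ex-post equilibrium. In deterministic dominant-strategy mechanisms, it gains at most a factor $O(\sqrt{\log m})$ over subadditivity. The obstacle is that a mechanism must reserve an item for every bidder who might buy it, and a short message cannot settle whether she will.

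We have not closed the remaining factor $\sqrt{\log(2m/\gamma)}$. It comes from the parameter $q$: logarithmically many random clauses are needed to cover most of a bidder's items. The proof also relies on public messages in Proposition~\ref{prop:splice}, and on $m$-bit values to exclude ties. It does not cover private channels or polynomially bounded integer values.

\appendix
\section{Proofs}

\subsection{Proofs for Section \ref{sec:frame}}

\begin{proof}[Proof of Proposition \ref{prop:splice}]
Write $Z=V(h)$. Let $h'$ be the first node on the path to $h$ at which $s_i(w)$ sends a message off that path, and let $h''$ be the next node on the path. For $j\ne i$, let $t_j$ agree with $s_j(v_j)$ on the subtree rooted at $h''$ and with $s_j(v'_j)$ elsewhere. The strategies $s_j(v_j)$ and $s_j(v_j')$ agree at $h'$ and at its ancestors. Hence, against $t_{-i}$, the strategy $s_i(v_i)$ produces the outcome of $v$, and $s_i(w)$ produces the outcome of $(w,v'_{-i})$. The inequality follows because $s_i(w)$ is dominant for $w$.
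\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prices}]
(i) The valuation $my\chi_f$ must receive $f$, since otherwise the welfare is at most $ny<my/\alpha$. It pays at most $my$.

(ii) The valuation $\Lambda_5\chi_f$ cannot receive $f$, since the welfare would be at most $n\Lambda_5<\Lambda_6/\alpha$. Its utility is therefore zero, so no option containing $f$ costs less than $\Lambda_5$.
\end{proof}

\subsection{Proofs for Section \ref{sec:lower}}

We begin with two observations. The quotas of at most $2q$ clauses sum to at most $s/4$, so for any family
\begin{equation}\label{eq:phi}
\phi_s(T,J)\ge 3s/4+|T\cap C_J|\qquad\text{if }|J|\le2q .
\end{equation}
If the family is spread and $q\le|J|\le2q$, then $|T\cap C_J|\ge|T\cap E|-R/4$, and so $\phi_s(T,J)>|T\cap E|$. For a spread family, therefore,
\begin{equation}\label{eq:2q}
r_s(T)\le\phi_s(T,J)\qquad\text{if }|J|\le 2q .
\end{equation}

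\begin{proof}[Proof of Proposition \ref{prop:gs}]
\textit{Step 1: each $r_s$ is a matroid rank function.} It is integer-valued and vanishes on $\varnothing$. Adding an item raises it by $0$ or $1$, because this holds for every term in the minimum. Checking each item separately gives
\begin{align*}
\phi_s(T,J)+\phi_s(T',J')&\ge\phi_s(T\cup T',J\cap J')+\phi_s(T\cap T',J\cup J'),\\
\phi_s(T,J)+|T'\cap E|&\ge\phi_s(T\cup T',J)+|T\cap T'\cap E| .
\end{align*}
Apply these inequalities, or the modularity of $|T\cap E|$, to terms attaining $r_s(T)$ and $r_s(T')$. Together with \eqref{eq:2q}, this shows that $r_s$ is submodular.

\textit{Step 2: if $s<s'$ and $r_{s'}(T+e)=r_{s'}(T)$, then $r_s(T+e)=r_s(T)$.} We may assume that $e\in E\setminus T$. Since $r_{s'}(T+e)<|(T+e)\cap E|$, we have $r_{s'}(T+e)=\phi_{s'}(T+e,J')$ for some $|J'|\le q$. As $\phi_{s'}(T,J')\ge r_{s'}(T)$, it follows that $e\notin C_{J'}$ and $\phi_{s'}(T,J')=r_{s'}(T)$.

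By \eqref{eq:phi}, $|T\cap E|\ge3s'/4>s=\phi_s(T,\varnothing)$. Hence $r_s(T)=\phi_s(T,J)$ for some $|J|\le q$. The function $J\mapsto|T\cap C_J|$ is submodular, and quotas increase with the scale, so
\[
\phi_s(T,J\cap J')+\phi_{s'}(T,J\cup J')\le\phi_s(T,J)+\phi_{s'}(T,J').
\]
By \eqref{eq:2q}, $\phi_{s'}(T,J\cup J')\ge\phi_{s'}(T,J')$. Thus $\phi_s(T,J\cap J')\le r_s(T)$. Since $e\notin C_{J\cap J'}$, we obtain $r_s(T+e)\le r_s(T)$.

\textit{Step 3: the sum is gross substitutes.} This is an instance of the criterion of \citet{Sh12}, which we verify directly. The sum is monotone and submodular. Fix $S$ and distinct $a,b,c\notin S$. We have $\Delta_{ab}r_s(S)=1$ if
\[
r_s(S+a)=r_s(S+b)=r_s(S+a+b)=r_s(S)+1,
\]
and $\Delta_{ab}r_s(S)=0$ otherwise. In the first case, $a$ and $b$ are parallel after contracting $S$. Parallelism is transitive, so at each scale none, one or all three of the pairs are parallel.

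Suppose that only $\{a,b\}$ is parallel at scale $s$, and only $\{a,c\}$ at a scale $s'>s$. Step 2 gives $r_s(S+a+c)=r_s(S+a)=r_s(S+c)$. Since $r_s(S+a)=r_s(S)+1$, the pair $\{a,c\}$ is also parallel at scale $s$, a contradiction. So all scales with exactly one parallel pair have the same pair. After summing over scales, the other two pairs have equal and minimal $\Delta$. The additive term of $u_\F$ does not affect $\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
(i) Adding clauses adds terms to each minimum, so it weakly lowers $u_\F$. For each scale, choose a basis $T_s\subseteq T\cap E$ of $T$ in the matroid $r_s$. Then $r_s(T_s)=|T_s|=r_s(T)\le s$. Say that $C$ spares $T$ if $|(T_s\cap Y)\setminus C|\le5s/8$ for every scale. By the inequality of \citet{Ho63} for sampling without replacement, a uniform $C$ fails with probability at most $\sum_se^{-s/32}\le2e^{-R/32}$.

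Suppose that $J$ includes an added clause built on a sparing set. Then $|T_s\cap C_J|\ge|T_s|-5s/8-1\ge|T_s|-3s/4$, so \eqref{eq:phi} gives $\phi_s(T_s,J)\ge|T_s|$. Hence $r_s(T_s)$ is unchanged. By monotonicity, so is $r_s(T)$.

(ii) The change only removes $e^*$ from some of the sets $C_\ell$.

(iii) Let $\ell$ index the clause on $B$, and use superscripts $\fl$ and $\di$ for the two families. Terms with $\ell\notin J$ are the same in both. Let $\ell\in J$. If $e^*\in T$, then passing from $B^{\fl}$ to $B^{\di}$ lowers both the total quota and $|T\cap C_J|$ by one, since no other clause contains $e^*$. So the two values of $T$ agree.

If $e^*\notin T$, then $\phi^{\di}_s(T,J)=\phi_s^{\fl}(T,J)+1$ whenever $\ell\in J$. Thus $r_s^{\di}(T)\ge r_s^{\fl}(T)$ at every scale. If $T$ is also lean, take the scale with $s\le|T\cap Y|<2s$. Then $|T\cap B|\le s/D-1$. For $|J|\le q$ with $\ell\notin J$, inequality \eqref{eq:2q} gives
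\[
\phi_s^{\di}(T,J)=\phi_s^{\fl}(T,J)\ge\phi_s^{\fl}(T,J+\ell)+1\ge r_s^{\fl}(T)+1 .
\]
Also $|T\cap E|\ge s=\phi_s^{\di}(T,\varnothing)$. Hence every term defining $r_s^{\di}(T)$ is at least $r_s^{\fl}(T)+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:narrow}]
If $X_i(v)$ is empty, the right-hand side is at most zero. Otherwise choose $f\in X_i(v)$. The top valuation $w+\Lambda_6\chi_f$ lies outside $Z_i$, so Proposition~\ref{prop:splice} gives
\[
U_i(w\mid v'_{-i})+\Lambda_6\ge U_i(w+\Lambda_6\chi_f\mid v'_{-i})\ge w(X_i(v))+\Lambda_6-p_i(v).
\]
For the last assertion, take $w=v_i$ and apply the inequality in both directions.
\end{proof}

The next two lemmas prepare the proof of Proposition~\ref{prop:node}.

\begin{lemma}\label{lem:absorb}
Suppose that, at some profile in a box $Z$, bidder $i$ receives $f$ and pays $p<\Lambda_5$. If some profile in $Z_{-i}$ blocks $f$, then $y\chi_f\in Z_i$ for every integer $y$ with $p<y\le\Lambda_6$.
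\end{lemma}

\begin{proof}
Otherwise, Proposition~\ref{prop:splice} gives $y\chi_f$ utility at least $y-p>0$ against the blocking profile. It then receives $f$ at a price of at most $p$, contrary to Proposition~\ref{prop:prices}(ii).
\end{proof}

Call a pair $(h,I)$ \textit{open} if $|I|\ge4$, every $V_k(h)$ contains a small valuation, and $\Lambda_6\chi_f\in V_k(h)$ for all $k\in I$ and $f\in M$. Then $h$ is not a leaf. Indeed, every bidder in $I$ receives $f$ when she has valuation $\Lambda_6\chi_f$ and the others are small, whereas a leaf fixes the allocation.

\begin{lemma}\label{lem:wide}
Let $(h,I)$ be open. Every wide cell of a bidder $j\in I$ contains $\Lambda_6\chi_f$ for all $f\in M$. Consequently, $j$ has at most one wide cell, and property (iii) of Proposition~\ref{prop:node} holds at $(h,I)$.
\end{lemma}

\begin{proof}
Let $Z_j$ contain a small valuation and a top valuation $w+\Lambda_6\chi_e$. Choose three other bidders in $I$, called \textit{helpers}. For each helper $k$, let $Z_k$ be her cell containing $\Lambda_6\chi_e$.

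\textit{Step 1: the item $e$.} Fix a helper $k$. Consider a box formed by $Z_j$, $Z_k$, and cells containing small valuations for everyone else. Against small valuations, $\Lambda_6\chi_e$ receives $e$ at a price of at most $\Lambda_1$, by Proposition~\ref{prop:prices}(i). The top valuation of $j$, with the others small, blocks $e$. By Lemma~\ref{lem:absorb}, $Z_k$ contains $\Lambda_2\chi_e$ and $\Lambda_4\chi_e$.

Now let $k$ have $\Lambda_2\chi_e$, let $j$ have her top valuation, and let the others be small. Bidder $j$ has utility at least $\Lambda_6-\Lambda_3$, so she receives $e$ and pays at most $\Lambda_3+\Lambda_0$. Bidder $k$ can block $e$ with $\Lambda_6\chi_e$. By Lemma~\ref{lem:absorb}, $Z_j$ contains $\Lambda_4\chi_e$ and $\Lambda_6\chi_e$.

\textit{Step 2: some helper can block $f\neq e$.} Let $Z$ be a box formed by $Z_j$, the three helper cells, and cells containing small valuations for everyone else. Each $Z_k$ contains a \textit{modest} valuation, meaning one of total value at most $\Lambda_2$. For integers $0\le y\le\Lambda_6$, put $w_y=\Lambda_4\chi_e+y\chi_f$. The cells of $j$ and of the helpers contain $w_0$.

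Suppose that $w_y\in Z_k$ and $w_{y+1}\notin Z_k$. Against modest valuations, $w_y$ has utility at least $\Lambda_4-\Lambda_3$. By Proposition~\ref{prop:splice}, $w_{y+1}$ has at least this utility against all of $Z_{-k}$. So $w_y$ has utility at least $\Lambda_4-\Lambda_3-1>0$ against all of $Z_{-k}$, and therefore always receives $e$ or $f$. Call such a valuation \textit{secure}.

The three helpers cannot all have secure valuations, since they would share two items. Hence some helper's cell contains $w_{\Lambda_6}$. With the others modest, this valuation blocks $f$.

\textit{Step 3: bidder $j$ can receive $f$.} Suppose first that $w_{2\Lambda_4}\in Z_j$. Against modest valuations it has utility at least $2\Lambda_4-\Lambda_3>\Lambda_4$, so it receives $f$. Otherwise, $j$ has a secure valuation $w_y$ with $y<2\Lambda_4$. Let a helper have $\Lambda_6\chi_e$, with the others modest. This blocks $e$, so $w_y$ cannot afford $e$ and receives $f$. In both cases, $j$ pays at most $3\Lambda_4<\Lambda_5$. Step 2 and Lemma~\ref{lem:absorb} give $\Lambda_6\chi_f\in Z_j$.

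Cells are disjoint, so the wide cell is unique. Finally, consider a box as in property (iii), with $j$'s cell wide. Suppose that a bidder with a small valuation in a narrow cell receives an item $f$. She pays at most $\Lambda_0$, and $j$ can block $f$. Lemma~\ref{lem:absorb} then places $\Lambda_6\chi_f$ in her cell, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:node}]
We descend the tree, starting from the root with $I=N$, and dismiss bidders from $I$ along the way. We maintain the following invariants:
\begin{enumerate}
\item[(a)] $(h,I)$ is open, and property (ii) holds;
\item[(b)] $\mu(V_i(h))\ge1-\eta\cdot\mathrm{depth}(h)$ for every $i\in I$;
\item[(c)] $|N\setminus I|<10\alpha$, and the sets $Y$ of the valuations $\bar v_i$, for $i\notin I$, contain pairwise disjoint $K$-subsets.
\end{enumerate}
They hold at the root. Let $I'$ be the set of bidders in $I$ whose narrow cells at $h$ have total $\mu$-measure at least $\eta$.

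The sets $Y$ of fewer than $10\alpha$ dismissed bidders cover at most $20\alpha K\le(m-1)/4$ items. By Hoeffding's inequality, a random $Y$ has more than $K$ items among these with probability at most $e^{-K/4}<\eta$. So we can dismiss bidders of $I'$ one at a time, giving each a valuation $\bar v_i$ in a narrow cell and preserving the disjointness in (c).

\textit{Case 1: $|N\setminus I|+|I'|<10\alpha$.} Dismiss all of $I'$. Every bidder in $I\setminus I'$ has a unique wide cell, which has measure at least $\mu(V_i(h))-\eta$. Move to the child given by these wide cells and by the cells of the valuations $\bar v_i$. Invariants (b) and (c) persist, and the new pair is open by Lemma~\ref{lem:wide}.

Property (ii) persists for the valuations that it already covered, because the box shrinks. The newly covered valuations are the new $\bar v_i$, and the small valuations of active bidders that lie in $V_i(h)$ but outside the wide cell. All of them lie in narrow cells at $h$, so property (iii) at $h$ applies to them.

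\textit{Case 2: $|N\setminus I|+|I'|\ge10\alpha$.} We stop. We claim that no bidder in $I$ has a wide cell that meets the support of $\mu$. Suppose that $j$ has one, and give her such a valuation. Dismiss bidders of $I'\setminus\{j\}$ until exactly $10\alpha-1$ bidders have been dismissed. Since $nL\eta<1$, invariant (b) provides one valuation in the support of $\mu$ that lies in $V_i(h)$ for all $i\in I$. Give it to all the remaining bidders.

By properties (ii) and (iii), the dismissed bidders receive nothing. The other bidders use only two sets $Y$, so \eqref{eq:bounds} bounds the welfare by $8Km+m+1\le9Km$. The optimum is at least $(10\alpha-1)Km>9\alpha Km$, a contradiction. The claim and invariant (b) give property (i).

The tree is finite and an open pair is never at a leaf, so Case 2 is eventually reached. At that node, $|I|>n-10\alpha\ge n/2$. Property (ii) holds by (a), and property (iii) by Lemma~\ref{lem:wide}.
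\end{proof}

The last two lemmas are for Proposition~\ref{prop:escalate}. We write $\|\cdot\|$ for total variation distance.

\begin{lemma}\label{lem:hide}
Fix $Y$, and let $\Sigma$ be the set of flexible and discounted clauses on $Y$. Let $\zeta$ be a symmetric function on $\Sigma^\kappa$ with at most $2^b$ values. For $\omega\in\Sigma$, let $\nu_\omega$ be the distribution of $\zeta(\Pi+\omega)$, where $\Pi$ is uniform on $\Sigma^{\kappa-1}$. For a uniform $K$-subset $B$ of $Y$,
\[
\mathbb E\,\|\nu_{B^{\fl}}-\nu_{B^{\di}}\|\le2\sqrt{b/\kappa}.
\]
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_\kappa$ be independent and uniform, and let $\nu$ be the distribution of $\zeta(\omega_1,\dots,\omega_\kappa)$. By independence, the mutual informations between $\zeta$ and the individual $\omega_\ell$ sum to at most the entropy of $\zeta$, which is at most $b$. By symmetry, each is at most $b/\kappa$. Each also equals the average over $\omega$ of the relative entropy of $\nu_\omega$ with respect to $\nu$. The inequalities of Pinsker and Jensen give $\mathbb E_\omega\|\nu_\omega-\nu\|\le\sqrt{b/\kappa}$. The triangle inequality completes the proof.
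\end{proof}

\begin{lemma}\label{lem:events}
With probability $1-o(1)$ as $m\to\infty$, all of the following hold.
\begin{enumerate}
\item[(E1)] For every $i\in I$, the family $\Pi_{i,1}+\dots+\Pi_{i,G}+B^{\fl}$ is spread.
\item[(E2)] For every $i\in I$, the valuation $v_i^{0,\xi_i}$ lies in a narrow cell.
\item[(E3)] At no profile in which the active bidders have valuations of the form $v_i^{g_i,x_i}$ does an active bidder have both a best option with $e^*$ and a best option without it.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $Y_i$, the family in (E1) is built on at most $G\kappa\le5L^{21}$ independent uniform $K$-subsets of $Y_i$. Each misses a fixed set of $R/4$ items with probability at most $2^{-R/4}$. The number of such sets is at most $(8eK/R)^{R/4}\le2^{qR/8}$, since $8eK/R=64e\alpha\le2^{q/2}$. So (E1) fails for $i$ with probability at most
\[
(5L^{21})^q\,2^{qR/8}\,2^{-qR/4}=(5L^{21}2^{-R/8})^q\le L^{-2}.
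\]
There are at most $\sqrt{4m}\le L$ bidders. By Proposition~\ref{prop:node}(i), (E2) fails with probability at most $nL\eta=o(1)$.

For (E3), fix $j\in I$ and condition on everything except $\xi_j$, with (E1) holding. There are at most $(G(G+1))^n\le m^{9n}$ choices of the indices $(g_i,x_i-\xi_i)_{i\in I}$. For each choice, the menu of $j$ and the valuation $v_j^{g_j,x_j}-x_j\chi_{e^*}$ do not depend on $\xi_j$. So at most one value of $\xi_j$ produces a tie. The total probability of a tie is at most $2\delta\,n\,m^{9n}$, which is $o(1)$ because $n\le2\sqrt m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:escalate}]
Under (E2), we obtain a first state by taking $v_i=v_i^{0,\xi_i}$ and $v^\circ=v$. We let $i_0$ be the bidder who receives $e^*$, or any active bidder if there is none. Inactive bidders receive nothing by Proposition~\ref{prop:node}(ii). We now describe a move from an arbitrary state $(v,v^\circ,i_0)$, and then bound the probability that some move fails.

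\medskip
\textit{Step 1: choosing the mover.} By \eqref{eq:bounds} and Definition~\ref{def:state}, the welfare at $v^\circ$ is at most
\begin{equation}\label{eq:welfare}
2m\sum_{i\in I}|X_i(v^\circ)\cap Y_i|+m+1 .
\end{equation}
Giving $A_i$ to each active bidder yields at least $nKm/2$. Suppose that no bidder in $I\setminus\{i_0\}$ receives a lean bundle. Then the sum in \eqref{eq:welfare} is at most $nR+2DK+2K$, and the welfare is at most
\[
2m(nR+3DK)=\frac{7nKm}{16\alpha}<\frac{nKm}{2\alpha},
\]
a contradiction. Let $i$ be the first bidder in $I\setminus\{i_0\}$ who receives a lean bundle at $v^\circ$, and let $(S,p)$ be her option there. Then $e^*\notin S$. Write $v_i=v_i^{g,x}$ and $U=U_i(v_i\mid v_{-i})$. By Proposition~\ref{prop:narrow}, $U=v_i(S)-p$.

The quantity \eqref{eq:welfare} is at most $3m^2$, so the approximation guarantee gives $x_j\le3\alpha m^2$ for all $j\in I$. Every valuation in $v$ therefore has total value at most $m^3$.

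\medskip
\textit{Step 2: choosing her new value for $e^*$.} All options in this step and the next belong to the menu at $v_{-i}$. Put
\[
u^{\fl}=u_{\F_{i,g}+B^{\fl}},\qquad u^{\di}=u_{\F_{i,g}+B^{\di}} .
\]
By Proposition~\ref{prop:compare}(ii), $u^{\fl}+x\chi_{e^*}\le v_i$, with equality on bundles without $e^*$. Let $(T^1,p^1)$ maximize $u^{\fl}(T)-p'$ over the options $(T,p')$ with $e^*\in T$, and let $W$ be the maximum. By Proposition~\ref{prop:prices}(i), such options exist and $W\ge-m^4$. Moreover, $W+x\le U\le m^3$.

Since $S$ is lean, Proposition~\ref{prop:compare}(iii) gives $u^{\di}(S)\ge v_i(S)+1$. Apply Proposition~\ref{prop:narrow} to the small valuation $u^{\di}+x\chi_{e^*}$ and the option $(S,p)$, which is realized at $v^\circ$. It shows that this valuation has utility at least $U+1$ against $v_{-i}$. Since $u^{\di}=u^{\fl}$ on bundles containing $e^*$, options with $e^*$ give it at most $W+x\le U$. Hence there is an option $(T^0,p^0)$ with
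\[
e^*\notin T^0\qquad\text{and}\qquad u^{\di}(T^0)-p^0\ge U+1 .
\]
We have $x\le U-W\le m^4+m^3$. So there is an $x'\in\Gamma_i$ with
\[
x\le U-W<x'\le U-W+1/2 .
\]
Each earlier move of $i$ raised her grid point, so $g+1\le G$.

\medskip
\textit{Step 3: hiding the decision.} For a list $\Pi$ of $\kappa$ flexible or discounted clauses on $Y_i$, define $\zeta_{i,g+1}(\Pi)$ as follows. If $\F_{i,g}+\Pi$ is not spread, it is a special symbol. Otherwise it records, for every $y\in\Gamma_i$, which cell contains $u_{\F_{i,g}+\Pi}+y\chi_{e^*}$, or that this valuation lies outside $V_i(h)$.

Say that the move \textit{succeeds} if both of the following hold:
\begin{enumerate}
\item[(M1)] every clause of $\Pi_{i,g+1}$ is built on a set that spares $T^1$ under $\F_{i,g}+B^{\fl}$;
\item[(M2)] there is a list $\Pi'$ of $\kappa-1$ flexible or discounted clauses, built on sets that spare $T^0$ under $\F_{i,g}+B^{\di}$, such that
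\[
\zeta_{i,g+1}(\Pi'+B^{\di})=\zeta_{i,g+1}(\Pi_{i,g+1}+B^{\fl}).
\]
\end{enumerate}
Assume success, (E1) and (E3). Put
\[
w=v_i^{g+1,x'},\qquad w^\circ=u_{\F_{i,g}+\Pi'+B^{\di}}+x'\chi_{e^*}.
\]
The family of $w$ is spread by (E1). By (M2), so is the family of $w^\circ$.

By Proposition~\ref{prop:compare}(i), every option without $e^*$ gives $w$ utility at most $U$, while $(T^1,p^1)$ gives it $W+x'>U$. So $w$ receives $e^*$. Likewise, every option with $e^*$ gives $w^\circ$ at most $W+x'\le U+1/2$, while $(T^0,p^0)$ gives it at least $U+1$. So $w^\circ$ does not receive $e^*$.

Since $w$ receives an item, Proposition~\ref{prop:node}(ii) shows that $w\in V_i(h)$. By (M2), $w$ and $w^\circ$ lie in the same cell.

\medskip
\textit{Step 4: the new state.} We claim that $(w,v_{-i})$ is a state, with witness $(w^\circ,v_{-i})$ and distinguished bidder $i$. The two profiles lie in one product of cells, and the cells of the active bidders other than $i$ are narrow. Inactive bidders receive nothing.

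Suppose that an active bidder $j\ne i$ receives $e^*$ at the new witness. By Proposition~\ref{prop:narrow}, she has the same utility $U'$ at both profiles. Apply that proposition also to the small valuation $v_j+\chi_{e^*}$. It has utility at least $U'+1$ in her menu at $(w,v_{-i})$. That menu therefore has an option with $e^*$ that gives $v_j$ utility $U'$. But at $(w,v_{-i})$ she receives a best option without $e^*$, since $e^*$ goes to $i$. This contradicts (E3). Hence nobody receives $e^*$ at the new witness.

It remains to show that the cell of $w$ is narrow. Otherwise it is wide, and by Proposition~\ref{prop:node}(iii), only $i$ receives any items at the new witness. She does not receive $e^*$, so the welfare is at most $4Km<nKm/(2\alpha)$, a contradiction. This proves the claim. The move replaces $x$ by $x'>x$ and changes no other $x_j$.

\medskip
\textit{Step 5: all moves succeed with high probability.} Reveal $B$, the sets $A_i$ and the shifts $\xi_i$ first, and reveal each pool only when a move first uses it. Continue as long as the moves produce states, breaking ties in a fixed way. Steps 1 and 2 depend only on what has been revealed. So, given the past, $T^0$ and $T^1$ are fixed and $\Pi_{i,g+1}$ is uniform.

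Let $\tau_{i,g+1}=\|\nu_{B^{\fl}}-\nu_{B^{\di}}\|$, where the distributions are those of Lemma~\ref{lem:hide} for $\zeta=\zeta_{i,g+1}$. By Proposition~\ref{prop:compare}(i), condition (M1) fails with conditional probability at most $2\kappa e^{-R/32}$. For the same reason, the values of $\zeta_{i,g+1}(\Pi'+B^{\di})$ on the lists $\Pi'$ allowed in (M2) have $\nu_{B^{\di}}$-measure at least $1-2\kappa e^{-R/32}$. The value $\zeta_{i,g+1}(\Pi_{i,g+1}+B^{\fl})$ has distribution $\nu_{B^{\fl}}$. Thus the move fails with conditional probability at most
\[
\tau_{i,g+1}+4\kappa e^{-R/32}.
\]

The variable $\tau_{i,g+1}$ is defined whether or not the move is attempted. The function $\zeta_{i,g+1}$ is symmetric and is determined by $Y_i$, $\xi_i$ and $\Pi_{i,1},\dots,\Pi_{i,g}$. Given these, $B$ is a uniform $K$-subset of $Y_i$. The function takes at most $2^{G(L+1)}+1\le2^{15L^5}$ values. Lemma~\ref{lem:hide} therefore gives $\mathbb E\,\tau_{i,g+1}\le8L^{-6}$.

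Each of the at most $nG\le5L^5$ pools is used at most once, and $e^{-R/32}\le L^{-25}$. So the probability that some attempted move fails is at most
\[
5L^5\big(8L^{-6}+4L^{17}L^{-25}\big)=o(1).
\]
By Lemma~\ref{lem:events}, with positive probability (E1)--(E3) hold and every attempted move succeeds. In that event, every state in the sequence is followed by another.
\end{proof}

\subsection{Proofs for Section \ref{sec:app}}

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
For the lower bound, let $L=\lfloor2^\gamma\rfloor\ge m$ and
\[
\alpha=\left\lfloor c\sqrt{\frac{m}{\gamma\log(2m/\gamma)}}\right\rfloor
\]
for a small absolute constant $c>0$. If $\alpha<2$, the bound is trivial. Otherwise, $\log\alpha\le\log(2m/\gamma)\le\gamma$. This gives $\alpha^2\log\alpha\log L\le c^2m$ and $\alpha\log\alpha\le c\sqrt m\le cn$, so Theorem~\ref{thm:main} applies.

For the upper bound, use the mechanism of \citet{QW24} with $k$ a sufficiently small constant multiple of $\gamma$. There are at most $m$ bidders, and each answer has at most $m+1$ bits. The communication is therefore at most $2^\gamma$ when $c_1$ is large enough.
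\end{proof}

\end{document}
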